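\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Tt}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}

\title{Hypercontractivity of Gaussian polynomials for all exponents and the Carbery--Wright inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2001 Carbery and Wright proved that a polynomial $P$ of degree $m$ in any number of Gaussian variables satisfies $|P|\le\varepsilon\|P\|_2$ with probability at most $Cm\,\varepsilon^{1/m}$. We show that the correct factor is $\sqrt m$ instead of $m$. This follows from a sharp comparison of moments: for all $0<p<q<\infty$, and for coefficients in any Banach space,
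$\|P\|_q\le(2q/p-1)^{m/2}\|P\|_p$. For no pair of exponents can the number $2q/p-1$ be lowered. In particular, the best constant in $\|P\|_2\le c^m\|P\|_1$ is $c=\sqrt3$. We also deduce that the least probability with which a nonconstant Gaussian polynomial of degree at most $m$ exceeds its mean is $e^{-m+O(m^{1/3})}$.
\end{abstract}

\maketitle

\section{Introduction and main results}

In 1973 Nelson \cite{Ne} established the hypercontractivity of the Ornstein--Uhlenbeck semigroup. One of its most frequently used consequences is that every scalar polynomial $P$ of degree at most $m$ on $\R^n$ satisfies
\begin{equation}\label{nelson}
\|P\|_q\le (q-1)^{m/2}\,\|P\|_2\,,\qquad q\ge2\,.
\end{equation}
Here and below all norms refer to the standard Gaussian measure $\gamma_n$. It follows that for any $0<p<q<\infty$ there is a least number $c(p,q)$ such that
\[
\|P\|_q\le c(p,q)^m\,\|P\|_p
\]
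for all $m$, all $n$ and all such $P$; see \cite[Chapter 5]{Ja97}. The problem is to find this number.

If $p=2k$ is an even integer, one can apply \eqref{nelson} to $P^k$. Other exponents are less accessible, and for $p\le1$ the semigroup is not hypercontractive at all. H\"older's inequality and \eqref{nelson} give
\begin{equation}\label{holder}
c(p,2)\le e^{2/p-1}\,,\qquad 0<p<2
\end{equation}
(see \cite{Ja97} and \cite[Section 9.5]{OD}). In the most important case $p=1$, Eskenazis and Ivanisvili \cite{EI} used complex hypercontractivity to lower the bound $e$ to $2.69076$. They work on the discrete cube, and their estimate passes to $\gamma_n$ by the central limit theorem.

Our first result solves the problem for all exponents. It even allows coefficients in a real or complex Banach space $X$. In that case $\|P\|_p$ stands for $(\int\|P(x)\|_X^p\,d\gamma_n(x))^{1/p}$.

\begin{Thm}\label{mainI}
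Let $0<p<q<\infty$. For all $m,n$, every Banach space $X$ and every polynomial $P:\R^n\to X$ of degree at most $m$,
\begin{equation}\label{main}
\|P\|_q\le\Big(\frac{2q}{p}-1\Big)^{m/2}\,\|P\|_p\,.
\end{equation}
The number $2q/p-1$ is optimal, already for real polynomials in one variable. Thus $c(p,q)=\sqrt{2q/p-1}$.
\end{Thm}

It matters that $p$ may be as small as $1/m$, because this is the range which governs the distribution of $P$ near zero. Continuing work of Bourgain \cite{Bou}, Carbery and Wright \cite[Theorems 7 and 8]{CW} proved that there is an absolute constant $C$ such that for $0\le p\le q<\infty$ and $\varepsilon>0$
\begin{equation}\label{cw1}
\|P\|_q^{1/m}\le C\,\frac{1+qm}{1+pm}\,\|P\|_p^{1/m}
\end{equation}
and
\begin{equation}\label{cw2}
\gamma_n\big\{\|P\|_X\le\varepsilon\|P\|_q\big\}\le C\,(1+qm)\,\varepsilon^{1/m}\,;
\end{equation}
see also Nazarov, Sodin and Volberg \cite{NSV}. As usual, $\|P\|_0=\exp\int\log\|P\|_X\,d\gamma_n$. The case $q=2$ of \eqref{cw2} is the standard anti-concentration inequality for Gaussian polynomials, used for instance in the invariance principle of \cite{MOO}.

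Both estimates hold for all log-concave probability measures, and in that generality they are optimal. For the Gaussian measure, however, the natural example $x_1^m$ only requires the square roots of the factors in \eqref{cw1} and \eqref{cw2}. Combining these estimates with \eqref{holder} does not improve the factor $m$, and as far as we know the gap between $m$ and $\sqrt m$ has remained open. Our second result closes it.

\begin{Thm}\label{mainII}
There is an absolute constant $C$ such that for all $m,n\ge1$, every Banach space $X$ and every nonzero polynomial $P:\R^n\to X$ of degree at most $m$ the following hold.
\begin{itemize}
\item[(1)] For $0\le p\le q<\infty$,
\[
\|P\|_q^{1/m}\le C\,\sqrt{\frac{1+qm}{1+pm}}\;\|P\|_p^{1/m}\,.
\]
\item[(2)] For $0\le q<\infty$ and $\varepsilon>0$,
\[
\gamma_n\big\{\|P\|_X\le\varepsilon\|P\|_q\big\}\le C\sqrt{1+qm}\;\varepsilon^{1/m}\,.
\]
\item[(3)] If $M$ is a median of $\|P\|_X$, then for $t>0$
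\[
\gamma_n\big\{\|P\|_X\ge t^mM\big\}\le 2\,e^{-t^2/C^2}\,.
\]
\end{itemize}
Apart from the value of $C$, all three estimates are optimal for every $m$.
\end{Thm}

We add some {\bf remarks on these two theorems}.

\vspace{2mm}

\noindent{\bf (1)} Theorem \ref{mainI} is a real Gaussian analogue of the estimate on which Defant and Frerick built their hypercontractive Bohnenblust--Hille inequality \cite[Lemma 3.1]{DF}, and which goes back to Bonami \cite{Bon}, Weissler \cite{We} and Bayart \cite{Ba}. It says that each $m$-homogeneous polynomial on $\C^n$ satisfies
\begin{equation}\label{df}
\|P\|_{L_2(\Tt^n)}\le\sqrt2^{\,m}\,\|P\|_{L_1(\Tt^n)}\,.
\end{equation}
The proof starts from an inequality in one complex variable, which thanks to analyticity survives at $p=1$. The continuous Minkowski inequality then carries it to $n$ variables without loss. The degree enters only through the factor $r^{-m}$ produced by a dilation with $r=1/\sqrt2$.

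Our proof also uses an inequality in one complex variable. Since $\gamma_n$ is not invariant under multiplication by unimodular complex numbers, the complex variable will be the size of a random translation of $\R^n$. The passage to $n$ variables will be made by the variational formula of Bou\'e--Dupuis and Borell. In Section 5 we show that \eqref{main} and the Gaussian form of \eqref{df} are the two ends of one family of inequalities.

\vspace{2mm}

\noindent{\bf (2)} Theorem \ref{mainII} fails for the class of all probability measures having a log-concave density with respect to $\gamma_n$. Indeed, $\gamma_1$ conditioned on a remote half-line is, after an affine change of variable, close to the exponential distribution, and there $x^m$ requires the factor $m$. So the restriction to convex subsets, on which the localization arguments of \cite{CW,NSV} rest, loses exactly the property we need.

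\vspace{2mm}

\noindent{\bf (3)} For $p=1$ and $q=2$ we obtain $\|P\|_2\le\sqrt3^{\,m}\|P\|_1$. By the central limit theorem, $\sqrt3$ is then a lower bound for the corresponding constant on the discrete cube. We do not determine that constant. Nor do we treat the separate extremal problem for polynomials lying in a single Wiener chaos, where the bound $e^{m/2}$ is known; see \cite{LC,IT}.

\vspace{2mm}

Finally, we ask how rarely a real polynomial can exceed its mean. Let $\beta_m$ be the infimum of $\gamma_n\{P>\int P\,d\gamma_n\}$ over all $n$ and all nonconstant real polynomials of degree at most $m$ on $\R^n$. The usual hypercontractive argument gives $\beta_m\ge\frac14e^{-2m}$ (see \cite[Section 9.5]{OD}). Our third result identifies the exponent.

\begin{Thm}\label{mainIII}
There is an absolute constant $C$ such that for all $m\ge1$
\[
\exp\big(-m-2m^{1/3}\big)\le\beta_m\le\exp\big(-m+Cm^{1/3}\big)\,.
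\]
\end{Thm}

\section{Further preliminaries}

A polynomial of degree at most $m$ with values in $X$ is a sum $P(x)=\sum_{|\alpha|\le m}a_\alpha x^\alpha$ with $a_\alpha\in X$. Every real Banach space embeds isometrically into a complex one. Hence we may assume that $X$ is complex, and $P$ is then defined on all of $\C^n$.

For $0<r<1$ we denote by $\omega_r$ the harmonic measure of the point $r$ on the unit circle $\Tt$. It is a probability measure with
\begin{equation}\label{moments}
\int_\Tt\zeta^k\,d\omega_r(\zeta)=r^{|k|}\,,\qquad k\in\mathbb Z\,.
\end{equation}
Every polynomial $F:\C\to X$ satisfies
\begin{equation}\label{jensen}
\log\|F(r)\|_X\le\int_\Tt\log\|F(\zeta)\|_X\,d\omega_r(\zeta)\,.
\end{equation}
To see this, choose a functional $x^*$ of norm one with $x^*(F(r))=\|F(r)\|_X$ and use the subharmonicity of $\log|x^*\circ F|$.

Let $(B_t)_{0\le t\le1}$ be a standard Brownian motion in $\R^n$, so that $B_1$ has law $\gamma_n$. By a \emph{drift} we mean a bounded, progressively measurable process $v=(v_t)_{0\le t\le1}$ with values in $\R^n$. We write
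\[
I(v)=\int_0^1v_t\,dt\,,\qquad \En(v)=\frac12\,\E\int_0^1|v_t|^2\,dt\,,
\]
where $|\cdot|$ is the Euclidean norm. For real $\lambda$ the process $\lambda v$ is again a drift, and $\En(\lambda v)=\lambda^2\En(v)$.

The following formula is due to Bou\'e and Dupuis \cite{BD} and Borell \cite{Bor}. For its use in proving functional inequalities see Lehec \cite{Le}. We include Borell's argument in the form needed here.

\begin{Lem}\label{borell}
If $\psi:\R^n\to\R$ is continuous and bounded from below, then
\[
\log\int e^{\psi}\,d\gamma_n=\sup_v\Big\{\E\,\psi\big(B_1+I(v)\big)-\En(v)\Big\}\,,
\]
where the supremum runs over all drifts.
\end{Lem}

\begin{proof}
Suppose first that $\psi$ is smooth and constant outside a compact set. The function $\Psi(t,x)=\log\E\,e^{\psi(x+B_{1-t})}$ has bounded derivatives of all orders on $[0,1]\times\R^n$. It satisfies $\Psi(1,\cdot)=\psi$ and
\[
\partial_t\Psi+\tfrac12\Delta\Psi+\tfrac12|\nabla\Psi|^2=0\,.
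\]
For a drift $v$ put $Y_t=B_t+\int_0^tv_s\,ds$. It\^o's formula gives
\[
\E\,\psi(Y_1)-\En(v)=\Psi(0,0)-\frac12\,\E\int_0^1\big|v_t-\nabla\Psi(t,Y_t)\big|^2dt\,.
\]
The last term vanishes if $Y$ is the strong solution of $dY_t=dB_t+\nabla\Psi(t,Y_t)\,dt$ with $Y_0=0$, and $v_t=\nabla\Psi(t,Y_t)$. This solution exists because $\nabla\Psi$ is bounded and Lipschitz. Since $\Psi(0,0)=\log\int e^\psi d\gamma_n$, the formula follows in this case.

In general, choose functions $\psi_k$ of the preceding kind with $\inf\psi\le\psi_k\le\psi$ and $\psi_k\to\psi$ pointwise. Fatou's lemma applied to $\E\,\psi_k(B_1+I(v))$ shows that the supremum is at most $\log\int e^\psi d\gamma_n$. Applied to $\int e^{\psi_k}d\gamma_n$, it gives the opposite inequality.
\end{proof}

We also use the Hermite polynomials $H_k$, defined by
\[
e^{yt-t^2/2}=\sum_{k\ge0}H_k(y)\,\frac{t^k}{k!}\,.
\]
They are orthogonal in $L_2(\gamma_1)$, and they satisfy $H_0=1$, $H_1(y)=y$ and $H_{k+1}(y)=yH_k(y)-kH_{k-1}(y)$.

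\section{A one-variable estimate and the proof of Theorem \ref{mainI}}

The next lemma plays a role similar to that of Bonami's inequality in the proof of \eqref{df}. It is a form of the classical Bernstein--Walsh inequality; compare the weighted estimates of Mhaskar and Saff \cite{MS}. Eskenazis and Ivanisvili \cite{EI} applied estimates of this type to the parameter of the noise operator. What we need is the exact balance between the factor $r^{-m}$ and the second moment of the measure.

\begin{Lem}\label{one}
Let $\kappa>1$ and $r=(2\kappa-1)^{-1/2}$. There is a probability measure $\mu$ on $[-1,1]$ with
\begin{equation}\label{second}
\int\lambda^2\,d\mu(\lambda)=\frac1\kappa
\end{equation}
such that for each $m$ and each polynomial $R:\C\to X$ of degree at most $m$
\begin{equation}\label{walsh}
\log\|R(1)\|_X\le m\log\frac1r+\int\log\|R(\lambda)\|_X\,d\mu(\lambda)\,.
\end{equation}
\end{Lem}

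\begin{proof}
Define
\[
\Lambda(\zeta)=\frac{r}{1+r^2}\Big(\zeta+\frac1\zeta\Big)\,.
\]
Then $\Lambda(r)=1$ and $\Lambda(\Tt)\subset[-1,1]$. Let $\mu$ be the image of $\omega_r$ under $\Lambda$. By \eqref{moments},
\[
\int\lambda^2\,d\mu(\lambda)=\frac{r^2}{(1+r^2)^2}\,(2+2r^2)=\frac{2}{r^{-2}+1}=\frac1\kappa\,.
\]
The function $F(\zeta)=\zeta^mR(\Lambda(\zeta))$ is a polynomial. We have $F(r)=r^mR(1)$, and $\|F\|_X=\|R\circ\Lambda\|_X$ on $\Tt$. So \eqref{jensen} yields \eqref{walsh}.
\end{proof}

We now give {\bf the proof of the inequality in Theorem \ref{mainI}}. Its optimality is the subject of the next section. Put $\kappa=q/p$, and let $r$ and $\mu$ be as in Lemma \ref{one}.

\vspace{1mm}

\noindent Step 1. We may assume that $\|P\|_X$ is bounded away from zero. Indeed, for $\delta>0$ the pair $(\delta,P)$ is a polynomial of degree at most $m$ with values in $\C\oplus_\infty X$, and its norm is $\max(\delta,\|P\|_X)$. Once \eqref{main} is known for these polynomials, we let $\delta\to0$ and use dominated convergence.

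Thus $u=\log\|P\|_X$ is continuous and bounded from below. It grows at most logarithmically, so all the expectations below are finite.

\vspace{1mm}

\noindent Step 2. Fix a drift $v$. At each point of the probability space,
\[
R(\lambda)=P\big(B_1+\lambda I(v)\big)
\]
is a polynomial of degree at most $m$ in $\lambda$. We apply \eqref{walsh} to it and take expectations. By Fubini's theorem,
\begin{equation}\label{step2}
\E\,u\big(B_1+I(v)\big)\le m\log\frac1r+\int\E\,u\big(B_1+\lambda I(v)\big)\,d\mu(\lambda)\,.
\end{equation}

\vspace{1mm}

\noindent Step 3. The measure $\mu$ lives on the real line, so each $\lambda v$ occurring in \eqref{step2} is a drift. Lemma \ref{borell} with $\psi=pu$ gives
\[
\E\,u\big(B_1+\lambda I(v)\big)\le\log\|P\|_p+\frac{\lambda^2}{p}\,\En(v)\,.
\]
We insert this into \eqref{step2}. By \eqref{second} we have $\int\lambda^2d\mu/p=1/q$, and therefore
\begin{equation}\label{step3}
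\E\,u\big(B_1+I(v)\big)-\frac1q\,\En(v)\le m\log\frac1r+\log\|P\|_p\,.
\end{equation}

\vspace{1mm}

\noindent Step 4. By Lemma \ref{borell} with $\psi=qu$, the supremum of the left side of \eqref{step3} over all drifts is $\log\|P\|_q$. Hence $\|P\|_q\le r^{-m}\|P\|_p$, which is \eqref{main}. \hfill$\Box$

\section{Hermite polynomials and optimal constants}

The following proposition completes {\bf the proof of Theorem \ref{mainI}}. It shows that \eqref{main} is attained up to a power of $m$.

\begin{Prop}\label{sharp}
Let $0<p<q<\infty$ and $P_m(x)=H_m\big(\sqrt{2/p}\;x\big)$. There is a constant $c>0$, depending only on $p$ and $q$, such that for all $m\ge1$
\[
\frac{\|P_m\|_q}{\|P_m\|_p}\ge c\;m^{-\frac12\left(1+\frac1p+\frac1q\right)}\Big(\frac{2q}{p}-1\Big)^{m/2}\,.
\]
\end{Prop}

\begin{proof}
Step 1. We bound $\|P_m\|_p$ from above. For real $y$ and $t=\sqrt m\,e^{i\theta}$,
\[
\re\Big(yt-\frac{t^2}2\Big)=\frac m2+\frac{y^2}4-\Big(\frac y2-\sqrt m\cos\theta\Big)^2 .
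\]
Cauchy's estimate for the generating function therefore gives
\[
|H_m(y)|\le A_m\exp\Big(\frac{y^2}4-\Big(\frac{|y|}2-\sqrt m\Big)_+^2\Big)\,,
\]
where $A_m=m!\,(e/m)^{m/2}\le e\sqrt m\,(m/e)^{m/2}$. For $y=\sqrt{2/p}\,x$ we have $py^2/4=x^2/2$. Hence
\begin{equation}\label{upper}
\|P_m\|_p^p\le\frac{A_m^p}{\sqrt{2\pi}}\int_\R e^{-\frac12(|x|-\sqrt{2pm})_+^2}\,dx
=A_m^p\Big(1+2\sqrt{pm/\pi}\Big)\,.
\end{equation}

\noindent Step 2. We bound $H_m$ from below to the right of its zeros. For $y\ge2\sqrt m$ and $0\le t\le m$ put
\[
\rho_t=\tfrac12\big(y+\sqrt{y^2-4t}\,\big)\,.
\]
This number decreases with $t$, increases with $y$, and satisfies $\rho_t(y-\rho_t)=t$.

We claim that $H_{k+1}(y)/H_k(y)\ge\rho_k$ for $0\le k<m$. For $k=0$ there is equality. If the claim holds for $k-1$, the recurrence gives
\[
\frac{H_{k+1}(y)}{H_k(y)}\ge y-\frac k{\rho_{k-1}}\ge y-\frac k{\rho_k}=\rho_k\,.
\]
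Consequently, integrating by parts and using $t/\rho_t=y-\rho_t$,
\[
\log H_m(y)\ge\int_0^m\log\rho_t\,dt=m\log\rho_m+\frac12(y-\rho_m)^2\,.
\]
Let $r=(2q/p-1)^{-1/2}$ and $y_0=\sqrt m\,(r+1/r)$. At $y=y_0$ we have $\rho_m=\sqrt m/r$ and $y_0-\rho_m=r\sqrt m$. Since the integral increases with $y$, we obtain
\begin{equation}\label{point}
H_m(y)\ge m^{m/2}\,r^{-m}\,e^{mr^2/2}\,,\qquad y\ge y_0\,.
\end{equation}

\noindent Step 3. Put $x_0=\sqrt{p/2}\;y_0$. From $1+r^{-2}=2q/p$ we get $x_0^2=qm(1+r^2)$. The usual lower bound for the Gaussian tail shows that
\[
\gamma_1[x_0,\infty)\ge c_1\,m^{-1/2}\,e^{-qm(1+r^2)/2}\,,
\]
with $c_1=c_1(p,q)>0$. Together with \eqref{point} this gives
\[
\|P_m\|_q\ge c_1^{1/q}\,m^{-1/(2q)}\,(m/e)^{m/2}\,r^{-m}\,.
\]
Comparison with \eqref{upper} finishes the proof.
\end{proof}

\section{Real and complex Gaussian variables}

This section makes the relation with \eqref{df} precise. It is not needed for the other two theorems. For $0\le\tau\le1$ let
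\[
W_\tau=\sqrt{\frac{1+\tau}2}\;G+i\,\sqrt{\frac{1-\tau}2}\;G'\,,
\]
where $G$ and $G'$ are independent with law $\gamma_n$. Thus $W_1$ is a standard real Gaussian vector and $W_0$ is a standard complex one.

\begin{Prop}\label{family}
Let $0<p<q<\infty$ and $0\le\tau\le1$. Every polynomial $P:\C^n\to X$ of degree at most $m$ satisfies
\[
\big(\E\|P(W_\tau)\|_X^q\big)^{1/q}\le\Big(1+(1+\tau)\Big(\frac qp-1\Big)\Big)^{m/2}\big(\E\|P(W_\tau)\|_X^p\big)^{1/p}\,.
\]
\end{Prop}

For $\tau=0$ the constant is $(q/p)^{m/2}$, the one familiar from Janson's holomorphic hypercontractivity \cite{Ja83}. For $p=1$ and $q=2$ it equals $\sqrt2^{\,m}$, as in \eqref{df}, and it increases to $\sqrt3^{\,m}$ as $\tau$ goes to $1$.

\begin{proof}
The case $\tau=1$ is Theorem \ref{mainI}, so let $\tau<1$. As before, we may assume that $u=\log\|P\|_X$ is bounded from below.

After a real linear change of variables, Lemma \ref{borell} in $\R^{2n}$ applies to $W_\tau$. Drifts now take values $w\in\C^n$, and in the definition of $\En$ the Euclidean norm is replaced by
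\[
|w|_\tau^2=\frac{2|\re w|^2}{1+\tau}+\frac{2|\im w|^2}{1-\tau}\,.
\]
Put $\kappa=q/p$ and $r^{-2}=(1+\tau)\kappa-\tau$. Each $w\in\C^n$ can be written uniquely as $w=g/r+\tau r\bar g$ with $g\in\C^n$. Define
\[
w(\zeta)=g/\zeta+\tau\zeta\bar g\,,
\]
so that $w(r)=w$. For $\zeta\in\Tt$ we have $|w(\zeta)|_\tau^2=2|g|^2+2\tau\re\big(\bar\zeta^2\sum_kg_k^2\big)$. By \eqref{moments},
\[
\int_\Tt|w(\zeta)|_\tau^2\,d\omega_r(\zeta)=2(1+\tau r^2)|\re g|^2+2(1-\tau r^2)|\im g|^2\,.
\]
On the other hand,
\[
|w|_\tau^2=\frac{r^{-2}+\tau}{1+\tau}\cdot2(1+\tau r^2)|\re g|^2+\frac{r^{-2}-\tau}{1-\tau}\cdot2(1-\tau r^2)|\im g|^2\,.
\]
The first fraction equals $\kappa$, and the second is at least $r^{-2}\ge\kappa$. Hence the integral is at most $|w|_\tau^2/\kappa$.

Apply this construction to the values of a drift $v$. We obtain drifts $v(\zeta)$ with $v(r)=v$ and $\int\En(v(\zeta))\,d\omega_r\le\En(v)/\kappa$. The function $\zeta^mP\big(W_\tau+I(v(\zeta))\big)$ is a polynomial in $\zeta$. So \eqref{jensen} and Lemma \ref{borell} give
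\begin{align*}
\E\,u\big(W_\tau+I(v)\big)&\le m\log\frac1r+\int_\Tt\E\,u\big(W_\tau+I(v(\zeta))\big)\,d\omega_r(\zeta)\\
&\le m\log\frac1r+\frac1p\log\E\|P(W_\tau)\|_X^p+\frac1q\,\En(v)\,.
\end{align*}
We conclude as in Step 4 of Section 3.
\end{proof}

\section{Proofs of Theorem \ref{mainII} and Theorem \ref{mainIII}}

\noindent{\bf (1) Proof of Theorem \ref{mainII}}:
Put $Q=\|P\|_X^{1/m}$, so that $\|Q\|_s=\|P\|_{s/m}^{1/m}$. In terms of $Q$, Theorem \ref{mainI} no longer mentions the degree:
\begin{equation}\label{Q}
\|Q\|_b\le\sqrt{2b/a-1}\;\|Q\|_a\,,\qquad 0<a\le b<\infty\,.
\end{equation}
In particular,
\begin{equation}\label{Q1}
\|Q\|_b\le\|Q\|_{1+b}\le\sqrt{2(1+b)}\;\|Q\|_1\,,\qquad b\ge0\,.
\end{equation}
From \cite[Theorem 8]{CW} we use only the case $q=1/m$ of \eqref{cw2}. It says that there is an absolute constant $C_0\ge1$ with
\begin{equation}\label{cw0}
\gamma_n\{Q\le s\}\le C_0\,\frac{s}{\|Q\|_1}\,,\qquad s>0\,.
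\end{equation}

Statement (2) follows by taking $s=\varepsilon^{1/m}\|Q\|_{qm}$ in \eqref{cw0} and applying \eqref{Q1}. The resulting bound is $C_0\sqrt{2(1+qm)}\,\varepsilon^{1/m}$.

For statement (1) put $a=pm$ and $b=qm$. If $a\ge1$, then $2b/a\le4(1+b)/(1+a)$, and \eqref{Q} suffices. Let $a<1$. By \eqref{cw0},
\[
\int\log^+\frac{\|Q\|_1}{C_0Q}\,d\gamma_n\le\int_0^\infty e^{-s}\,ds=1\,.
\]
Hence $\|Q\|_1\le eC_0\|Q\|_0\le eC_0\|Q\|_a$, and \eqref{Q1} gives
\[
\|Q\|_b\le2eC_0\sqrt{\frac{1+b}{1+a}}\;\|Q\|_a\,.
\]

For statement (3) let $s\ge\sqrt e$ and $b=\frac12(1+s^2/e)$, so that $b\ge1$. Markov's inequality and \eqref{Q} yield
\[
\gamma_n\{Q\ge s\|Q\|_1\}\le\Big(\frac{\sqrt{2b-1}}{s}\Big)^b=e^{-b/2}\le e^{-s^2/(4e)}\,.
\]
After multiplication of the right side by $2$, this bound holds for all $s>0$. Moreover, \eqref{cw0} implies $\|Q\|_1\le2C_0M^{1/m}$. Taking $s=t/(2C_0)$, we get (3) with $C=4\sqrt e\,C_0$.

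To see the optimality, take $P(x)=x_1^m$, so that $Q=|x_1|$. Up to absolute factors, $\|Q\|_b$ equals $\sqrt{1+b}$ for all $b\ge0$, and $\gamma_n\{Q\le s\}$ equals $\min(s,1)$. Also, $Q$ has Gaussian tails. So, up to the value of $C$, this polynomial attains (1) and (3), and it attains (2) whenever the bound in (2) is at most $1$. \hfill$\Box$

\vspace{3mm}

\noindent{\bf (2) Proof of Theorem \ref{mainIII}}:
Let $P$ be real and nonconstant, of degree at most $m$. We may assume that $\int P\,d\gamma_n=0$. Put $A=\{P>0\}$, $\eta=\frac12m^{-1/3}$ and $q=1/(1-\eta)$. H\"older's inequality and Theorem \ref{mainI} give
\[
\frac12\|P\|_1=\int_AP\,d\gamma_n\le\gamma_n(A)^\eta\,\|P\|_q
\le\gamma_n(A)^\eta\Big(\frac{1+\eta}{1-\eta}\Big)^{m/2}\|P\|_1\,.
\]
Since $\eta\le1/2$, we have
\[
\frac1{2\eta}\log\frac{1+\eta}{1-\eta}=\sum_{j\ge0}\frac{\eta^{2j}}{2j+1}\le1+\eta^2\,.
\]
Therefore
\[
\log\gamma_n(A)\ge-\frac{\log2}{\eta}-m-m\eta^2\ge-m-2m^{1/3}\,.
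\]

For the upper bound we use the classical polynomial from Gauss quadrature. Let $k=\lceil m/2\rceil$, let $\xi\ge0$ be the largest zero of $H_k$, and put
\begin{equation}\label{example}
P(x)=H_k(x)\,\frac{H_k(x)}{x-\xi}\,.
\end{equation}
This polynomial has degree $2k-1\le m$, and its mean is zero by orthogonality. It is positive exactly on $(\xi,\infty)$. Hence $\beta_m\le e^{-\xi^2/2}$.

By the recurrence, $\xi$ is the largest eigenvalue of the symmetric tridiagonal $k\times k$ matrix with zero diagonal and off-diagonal entries $\sqrt1,\dots,\sqrt{k-1}$. Let $1\le\ell\le k$. In the last $\ell\times\ell$ principal submatrix these entries are at least $\sqrt{k-\ell}$. Testing with the vector $\big(\sin\frac{\pi j}{\ell+1}\big)_{j=1}^\ell$ gives
\[
\xi\ge2\sqrt{k-\ell}\,\cos\frac\pi{\ell+1}\,,\qquad\text{so that}\qquad
\frac{\xi^2}2\ge2k-2\ell-\frac{2\pi^2k}{\ell^2}\,.
\]
With $\ell=\lceil k^{1/3}\rceil$ we obtain $\xi^2/2\ge m-Cm^{1/3}$. \hfill$\Box$

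\vspace{3mm}

We close with the dual form of Theorem \ref{mainIII}. It tells how much Gaussian mass can be removed, in any dimension, without losing the possibility of reproducing the first $m$ moments.

\begin{remark}
Let $A\subset\R^n$ be a Borel set with $\gamma_n(A)>1-\exp(-m-2m^{1/3})$. Then there is a finitely supported probability measure on $A$ which has the same moments as $\gamma_n$ up to order $m$.

Indeed, otherwise the vector $(\int x^\alpha d\gamma_n)_{1\le|\alpha|\le m}$ would lie outside the convex hull of the vectors $(x^\alpha)_{1\le|\alpha|\le m}$, $x\in A$. Separation in finite dimensions would give a nonconstant real polynomial $P$ of degree at most $m$ with $P\le\int P\,d\gamma_n$ on $A$. This contradicts Theorem \ref{mainIII}.

Conversely, the set where the polynomial \eqref{example} is negative carries no such measure, and its complement has measure at most $\exp(-m+Cm^{1/3})$.
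\end{remark}

\end{document}
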